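\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\bar{\overline}
\def\a{\alpha}
\def\e{\epsilon}
\def\o{\omega}
\def\P{\mathbb P}
\def\cO{\mathcal O}
\def\cC{\mathcal C}
\def\cG{\mathcal G}
\def\cN{\mathcal N}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\cZ{\mathcal Z}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
\def\tX{\widetilde X}
\def\bN{\bar N}
\def\bM{\bar M}
\def\bT{\bar T}
\def\Mg{\overline M_g}
\def\FMg{\overline{\mathcal M}_g}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\title[Log canonical models]{Log canonical models for the moduli space of curves: Arbitrary characteristic}
\author{Claude}
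\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that, in every characteristic, the log canonical ring of
$(\FMg,\a\delta)$ is finitely generated for $\a>3/8$ and $g\ge5$, and that
the log canonical model is a moduli space of locally planar curves. The same
holds for $\a>5/9$ in genus three and $\a>8/17$ in genus four. In
characteristic $p$, the moduli spaces are invariant theory quotients of a
space of canonical rings equipped with their Cartier operators. An appendix
deduces the case of characteristic zero.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Hassett--Keel program seeks modular interpretations of the spaces
\[
\Mg(\a)=\Proj\bigoplus_{n\ge0}\Gamma\big(\FMg,n(K_{\FMg}+\a\delta)\big),
\]
where $\a\in[0,1]$ is rational and $n\a$ is integral. In characteristic zero,
Hassett and Hyeon \cite{HH1} identified $\Mg(\a)$ for $7/10<\a\le9/11$ with
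Schubert's space of pseudostable curves. They went on to construct the flip at
$7/10$ \cite{HH2}, and Alper, Fedorchuk, Smyth and van der Wyck constructed the
flip at $2/3$ \cite{AFSW,AFS2}. The next step, expected at $19/29$, is
Problem 5.7 of \cite{AHL}.

In positive characteristic there is a more basic difficulty. The finite
generation theorem of \cite{BCHM} is unavailable, as is the basepoint-freeness
theorem used in \cite{HH1}, so it is not clear that $\Mg(\a)$ is a projective
variety. Reduction from characteristic zero gives this only outside an
unspecified finite set of primes.

In this paper we prove finite generation and modularity together, with no
restriction on the characteristic. Let $k$ be an algebraically closed field and
let $g\ge3$. A curve is \emph{locally planar} if it is formally isomorphic at
each point to a divisor on a smooth surface. It may be nonreduced. Consider
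the stack of projective locally planar curves of arithmetic genus $g$ such that
\begin{enumerate}
\item $h^0(\cO)=1$ and $\o$ is ample;
\item $\o^2$ is globally generated and $H^1(\o^n)=0$ for $n\ge2$.
\end{enumerate}
Let $\cV$ be its largest smooth open substack in which the complement of $\FMg$
has codimension at least two. Put $\lambda_n=\det H^0(\o^n)$. Then
\[
K_{\FMg}+\a\delta=(2-\a)\Lambda_t,\qquad
\Lambda_t=\lambda_2-(1+t)\lambda_1,\qquad t=\frac{11-12\a}{2-\a},
\]
and multiples of $\Lambda_t$ have the same sections on $\cV$ as on $\FMg$. Let
$\FMg(\a)\subset\cV$ be the open substack where these sections do not all
vanish. Set $\a_3=5/9$, $\a_4=8/17$, and $\a_g=3/8$ for $g\ge5$.

\begin{thm}\label{T:main1}
Let $k$ have any characteristic, and let $\a_g<\a\le9/11$. The log canonical
ring of $(\FMg,\a\delta)$ is finitely generated, and $\Mg(\a)$ is the adequate
moduli space of the smooth stack of locally planar curves $\FMg(\a)$.
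\end{thm}

Adequate moduli spaces \cite{Alp} axiomatize GIT quotients. In characteristic
zero they are the good moduli spaces.

In characteristic $p$ the moduli problem has an intrinsic description. The
trace of Frobenius on a Gorenstein curve gives the \emph{Cartier operator}
\[
\cC:H^0(\o^{pn+1})\to H^0(\o^{n+1}),\qquad \cC(f^p\sigma)=f\,\cC(\sigma).
\]
A \emph{Cartier filtration} is a collection of decreasing $\mathbb Z$-filtrations
on the spaces $H^0(\o^n)$, $1\le n\le10$, with the following property. If
$\sigma$ is a product of elements of weights $a_1,\dots,a_l$, then $\sigma$ has
weight at least $\sum a_i$ and $\cC(\sigma)$ has weight at least $\sum a_i/p$,
whenever these elements are defined and have degree at most $10$. Write $w_n$
for the total weight of $H^0(\o^n)$.

\begin{thm}\label{T:main2}
Let $k$ have characteristic $p>0$, and let $\a_g<\a\le9/11$. If $g=5$, assume
$\a>17/41$.
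\begin{enumerate}
\item A curve in $\cV$ belongs to $\FMg(\a)$ if and only if
$(2-\a)w_2\ge13(1-\a)w_1$ for all its Cartier filtrations.
\item The stack $\FMg(\a)$ changes at only finitely many values of $\a$, all
rational.
\end{enumerate}
In genus five the stack and its moduli space are constant for
$3/8<\a<17/41+\e$.
\end{thm}

For $g\le5$ the interval $\a>\a_g$ is the whole range in which the divisor is
big in characteristic zero. For $g\ge6$ we make no claim when $\a\le3/8$. At
$3/8$ the character computations of \cite{AFS1} predict elliptic fourfold
points, which are not planar. We do not enumerate the critical values.

Like Mumford \cite{Mum} and Schubert \cite{Sch}, we identify the semistable
points of a quotient problem by elimination. We do this over a valuation ring,
where semistable reduction minimizes a function on a space of lattices
(cf.\ \cite{Bur,SW}). Section~\ref{S:model} shows that minimizing a certain
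function, built from adjoint linear series, produces a locally planar curve.
Section~\ref{S:cartier} shows that a lattice stable under $\cC$ nearly contains
these adjoint series. The use of Frobenius traces in place of vanishing
theorems is familiar from \cite{Schw,Pat}. Section~\ref{S:git} constructs the
quotient.

We close with some related work. In characteristic zero the program is complete
in genus three \cite{HL} and four \cite{ADLW}. Codogni, Tasin and Viviani
\cite{CTV} construct the spaces of the first flip when the characteristic is
large with respect to $g$. Tasin and Viviani \cite{TV} study a numerical
stability condition defined by reduced Gorenstein degenerations. They show that
it recovers $\FMg$ for $\a>9/11$, and they classify the singularities it permits
for $\a\ge5/9$. Theorem~\ref{T:main2} is a criterion of the same kind, with a
different class of degenerations.

Until the appendix, $k$ has characteristic $p>0$. Until \S\ref{S:five}, $t$ is
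a rational number with
\begin{equation}\label{E:t}
0<t<\min(4,\,5-6/g).
\end{equation}
This includes the range of Theorem~\ref{T:main2}.

\section{R\'esum\'e of lattices and semistable models}\label{S:lattices}

Let $K=k((\pi^{\mathbb R}))$ be the field of Hahn series, with valuation ring
$(R,\m)$. It is algebraically closed and spherically complete. Schemes and
sheaves over $R$ will be finitely presented; see \cite{FK} for the finiteness
theorems in this setting. A subscript $0$ denotes the special fiber of a scheme.

A \emph{lattice} in a finite-dimensional $K$-vector space is the $R$-span of a
basis. We write $\bN=N\otimes k$, and call an element of $N$ \emph{general} if
its reduction is. Lengths of torsion modules are normalized by
$\len(R/\pi^a)=a$. Degrees of lattices are defined, up to a constant, by
$\deg N-\deg N'=\len(N/N')$ for $N'\subset N$. Every ultrametric norm over $K$ is
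diagonalizable, so lattices form a complete metric space for
\[
d(N,N')=\min\{a:\pi^aN\subset N',\ \pi^aN'\subset N\}.
\]

Fix a smooth curve $C$ of genus $g$ over $K$, and put $V_n=H^0(C,\o^n)$. A
\emph{$\cV$-model} of $C$ is a flat projective model with special fiber in $\cV$.

The letter $v$ denotes the valuation of $K(C)$ along a component of the special
fiber of some semistable model. For a rational section $\sigma$ of $\o^n$, let
$w_v(\sigma)$ be its valuation relative to a local generator of $\o^n$ on that
model. This is the weight function of \cite{MN,Tem}, and we use three of its
standard properties.
\begin{itemize}
\item It is independent of the model.
\item On any semistable model, a generator of $\o$ at the center of $v$ has
$w_v\ge0$.
\item If $v$ lies on the skeleton of an annulus, the residue of a regular
$1$-form $\eta$ on that annulus has valuation at least $w_v(\eta)$.
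\end{itemize}
For a lattice $N\subset V_1$ let $w_v(N)$ be the minimum of $w_v$ on $N$, and set
\begin{align*}
N^\sharp&=\{\eta\in V_1:w_v(\eta)\ge\min(0,w_v(N))\text{ for all }v\},\\
T_n(N)&=\{\sigma\in V_n:w_v(\sigma)\ge(n-1)\min(0,w_v(N))\text{ for all }v\}.
\end{align*}
These do not change if $N$ is enlarged inside $N^\sharp$.

\begin{lemma}\label{L:resolve}
There are a semistable model $\tX$ and an effective vertical Cartier divisor $D$
such that $L=\o_{\tX}(D)$ has the following properties.
\begin{enumerate}
\item $N\subset H^0(L)$, and $N$ generates $L$ along the support $|D|$.
\item $L$ is nef, of positive degree on each component of $\tX_0$ not in $|D|$.
\item $N^\sharp=H^0(L)$ and $T_n(N)=H^0(\o_{\tX}\otimes L^{n-1})$ for $n\ge1$.
\item For $q=p^e$, $e\ge0$, the module $\cC^e(T_{q+1}(N))\subset T_2(N)$
generates $L^2$ outside $|D|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a semistable model on which $N$ generates an invertible sheaf $\o(F)$.
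View $F$ as a function on the dual graph, linear with integer slope on each
edge. Subdivide so that $F$ does not change sign on any edge, and put
$D=\max(F,0)$. Then (1) holds.

On a component of genus $h$ with $D=0$, the degree of $L$ is
$2h-2+\sum(1+s_i)$, where the $s_i\ge0$ are the outgoing slopes of $D$. This is
positive except on rational tails of slope $0$ or $1$ and on rational bridges
with both slopes $0$. Contracting these one at a time preserves (1) and yields
(2).

The coefficient of $D$ at a component $v$ is $-\min(0,w_v(N))$. For arbitrary
$v$, a local generator of $L$ has $w_v\ge\min(0,w_v(N))$. This gives (3).

The sheaves $\o\otimes L^j$, $j\ge0$, have free $H^1$, so their cohomology
commutes with base change. By duality, (4) says that the evaluation class of a
point $x\in\tX_0\setminus|D|$ in $H^1(\tX_0,L^{-1})$ is not killed by the $e$th
Frobenius. Suppose it is. If $x$ is smooth, then $L^{-q}(qx)$ has a section not
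vanishing at $x$. This bundle has nonpositive degree on every component and
negative total degree, so that is impossible. If $x$ is a node, then $L^{-q}$
has a nonzero section on the normalization of a component through $x$,
contrary to (2).
\end{proof}

Let $N^n$ be the image of $\Sym^nN$ in $V_n$, and define
\[
M(N)=N^2+T_2(N),\qquad \Phi(N)=\deg M(N)-(1+t)\deg N .
\]

\begin{thm}\label{T:key}
There is a constant $c>0$ with the following property. For each lattice
$N_\circ\subset V_1$ there is a $\cV$-model $X$ such that $N=H^0(X,\o_X)$
satisfies
\[
\Phi(N)+c\,d(N,N_\circ)\le\Phi(N_\circ),\qquad
H^0(X,\o_X^n)=N^n+T_n(N)\quad(n\ge1).
\]
\end{thm}

\section{Constructing the locally planar model}\label{S:model}

This section proves Theorem~\ref{T:key}. We choose $N$ by a variational
principle, and obtain $X$ by pinching $\tX$ along the map that $N$ defines on
$D$. We then show in turn that $X_0$ is Gorenstein, locally planar, and a point
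of $\cV$.

\subsection{Two inequalities}
Take $c>0$ smaller than the reciprocal of the denominator of $t$. The function
$\Phi$ is continuous. It is bounded below on the sublattices of
$N_\circ^\sharp$, since $T_2(N)$ always contains the bicanonical lattice of the
stable model. Ekeland's variational principle \cite{Eke} therefore gives
$N\subset N_\circ^\sharp$ with $\Phi(N)+c\,d(N,N_\circ)\le\Phi(N_\circ)$ and
\begin{equation}\label{E:ekeland}
\Phi(N')\ge\Phi(N)-c\,d(N,N')\quad\text{for all }N'\subset N_\circ^\sharp .
\end{equation}
Note that $N^\sharp\subset N_\circ^\sharp$. Fix this $N$, take $\tX,D,L$ as in
Lemma~\ref{L:resolve}, and write $M=M(N)$, $T_n=T_n(N)$ and $T=T_2$.

Let $\bT$ be the \emph{image} of $T$ in $\bM$. The kernel of the surjection
$\Sym^2\bN\to\bM/\bT$ cuts out a subscheme $\Sigma\subset\P(\bN)$. Let
$\cZ\subset\P(N)$ be the scheme-theoretic image of $D$, and let $Z=\cZ_0$. Since
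$T=H^0(L^2(-D))$, we have $Z\subset\Sigma$. We write $h_Y$ for the Hilbert
function of a subscheme $Y\subset\P(\bN)$.

Let $P\subset\bN$ be a subspace of codimension $r>0$. Lift it to a direct
summand $\widetilde P\subset N$, and put $N_\e=\widetilde P+\pi^\e N$. Call a
functional on $\bM$ \emph{mobile} if a lift $M\to R$ maps $T_2(N_\e)$ into
$\pi^\e R$ for all small $\e>0$. The choices of lifts do not matter. Set
\[
a=\dim\bM/(P\bN+\bT),\qquad b=\dim\{\text{mobile functionals killing }P^2\}.
\]

\begin{lemma}
We have
\begin{equation}\label{E:lower}
a+b\le(1+t)r<5r .
\end{equation}
If $P\subset\bN$ is a subspace which vanishes on $\tX_0$, then in $\bM$
\begin{equation}\label{E:raise}
\dim P\bN+\dim P^2\ge(1+t)\dim P .
\end{equation}
\end{lemma}
\begin{proof}
For small $\e$, the module $M/M(N_\e)$ surjects onto $(R/\pi^{2\e})^a$ and onto
$(R/\pi^\e)^b$. So its length is at least $\e(a+b)$. Now \eqref{E:ekeland} gives
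$a+b\le(1+t)r+c$, and $c$ may be dropped by integrality.

For \eqref{E:raise}, use $N'=N+\pi^{-\e}\widetilde P\subset N^\sharp$. Here
$T_2(N')=T$, and $M(N')/M$ has length $\e(\dim P\bN+\dim P^2)$.
\end{proof}

Functionals killing $\bT$ are mobile. Thus $a\ge h_Y(2)$ and $b\ge h_{Y'}(2)$
whenever $P$ vanishes on $Y\subset\Sigma$ and $P^2$ vanishes on
$Y'\subset\Sigma$.

Further mobile functionals arise as follows. Suppose that $w_v(N)<0$ and that
$P$ vanishes at the center of $v$. Then $w_v(N_\e)=w_v(N)+\e<0$ for small $\e$,
so
\begin{equation}\label{E:mobile}
w_v(\sigma)\ge w_v(N)+\e\quad\text{for }\sigma\in T_2(N_\e).
\end{equation}

\subsection{Analysis of the quadrics}
Taking $r=1$ in \eqref{E:lower} shows that the tangent spaces of $\Sigma$ have
dimension at most two. Hence a component $S$ of dimension greater than one is a
smooth surface, open and closed in $\Sigma$. If $S$ spans $\P^{r-1}$, cutting by
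hyperplanes gives $h_S(2)\ge3r-3$, whereas $2h_S(2)<5r$. So $r\le5$ and
$h_S(2)=3r-3$, and $S$ is a plane, a quadric or a cubic scroll. The directrix of
a cubic scroll would give $(r,a,b)$ with $r=2$, $a\ge3$, $b\ge7$. Thus $S$ is a
plane or a quadric.

\begin{lemma}\label{L:exc}
Let $S$ be a connected component of $\Sigma$ containing a one-dimensional
component of $Z$. Then $S$ is neither a surface nor a complete intersection of
three quadrics in a $\P^4$.
\end{lemma}
\begin{proof}
Assume the contrary.

\emph{Step 1: $|D|=\tX_0$.} Take a connected component of $|D|$ which maps onto
a curve in $S$. If it is not all of $\tX_0$, it meets a component
$Y\not\subset|D|$ at a node $y$. Near $y$ we have $D=\{u^j=0\}$, where $j\ge1$ and
$u$ restricts to a coordinate on $Y$. Let $s\in N$ generate $L$ at $y$, and let
$\ell(\sigma)\in R$, for $\sigma\in M$, be the residue of $\sigma/s$ on the annulus
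at $y$.

The reduction $\bar\ell$ factors through $\cO_{Y,y}/u^{j+1}$, and $\bT$ maps into
$(u^j)$. The bundle $L$ has positive degree on each connected component of the
normalization of $\tX_0$ at $y$. Hence $\o\otimes L$ is generated at $y$, and
$\bar\ell(\bT)\ne0$. Let $x\in S$ be the image of $y$. By \eqref{E:mobile},
$\bar\ell$ is mobile for every $P$ vanishing at $x$.

If $S$ is a surface, let $P$ consist of the forms vanishing at $x$. As $S$ is
smooth, its ideal satisfies $I_S\cap\m_x^2=\m_xI_S$, and this maps into
$(u^{j+1})$. So $\bar\ell$ kills $P^2\cap\bT$. After adding a functional on
$\bM/\bT$, it kills $P^2$. This gives $a+b\ge1+4$ with $r=1$.

If $S$ is a complete intersection, let $P$ consist of the forms vanishing on
$S$. Then $P^2$ maps into $(u^{2j})$, so $a+b\ge12+13$ with $r=5$. Both cases
contradict \eqref{E:lower}.

\emph{Step 2: a hyperplane section.} Now $Z\subset S$. Let $P$ consist of the
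forms vanishing on $S$. By \eqref{E:mobile}, $T_2(N_\e)\subset\pi^\e T$, so
$b=\dim\bM/P^2$.

Let $\Gamma\subset\tX$ be the zero scheme of a general $s\in N$, and trivialize
$L|_\Gamma$ by a second general element. Put
$\tau=\cO_\Gamma(-D)\subset\m\cO_\Gamma$. Let $B\subset\cO_\Gamma$ be the image of
$M$, and let $E\subset\cO_\Gamma$ be the algebra generated by $\tau$ and the image
of $N$. It is free of rank $2g-2$. The sequence
$0\to\o\to\o\otimes L\to\tau\to0$ shows that the sum of the residues of
$\sigma/s$ maps $\tau$ onto $R$, with kernel the image of $T$. This sum vanishes
on $B$, so $B$ is a direct summand of $B+\tau$.

Suppose $S$ is a complete intersection. Then $24\le5(1+t)$, so $g\ge6$ by
\eqref{E:t}. The image $\bar\tau$ of $\tau$ in $\bar E$ has codimension at most
$8$, hence dimension at least $2$. So $\bT$ has nonzero image in $\bar E$. But $P$
maps into $\bar\tau$, and $\bar\tau^2=0$. Thus $\bT\not\subset P^2$, and again
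$a+b\ge25$.

\emph{Step 3: planes and quadrics.} We claim that $P^2$ maps to zero in
$\bar B$. Work in the hyperplane $\{s=0\}\subset\P(N)$. Its special fiber meets
$S$ in a line or smooth conic $Y$. Let $J$ be the ideal sheaf generated by the
quadrics that map into $T$. Near $Y$, the special fiber of $V(J)$ is $Y$.

Choose a lift of $Y$ to a line or conic over $R$, with ideal $I$, and a number
$\mu>0$ such that $J\subset I_\mu:=I+(\pi^\mu)$. Flatness of the lift implies
$J+(\pi^\mu)=I_\mu$ near $Y$. In particular the lift is determined modulo
$\pi^\mu$. The possible $\mu$ are bounded because $T$ is a lattice, so by
spherical completeness we may take $\mu$ maximal.

Let $\cN^*$ be the conormal bundle of $Y$ in the special fiber of the
hyperplane, and consider
\[
J\longrightarrow I_\mu\otimes\cO_Y=\cN^*\oplus\cO_Y .
\]
The first component is surjective. If the cokernel had rank one, the image
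would be the graph of a section of $\cN$. Moving the lift by $\pi^\mu$ times that
section would then increase $\mu$. So the cokernel has finite length.

The image of $J(2)$ is globally generated on $Y\simeq\P^1$, so it has no $H^1$.
Also the quadrics in $I_\mu$ surject onto $H^0(\cN^*(2)\oplus\cO_Y(2))$. They
therefore surject onto the cokernel, and onto its quotient
$I_\mu(E/\tau)\otimes k$. By Nakayama's lemma,
\[
E_1:=I_\mu E+\tau=\pi^\mu E+\tau\quad\text{is contained in}\quad B+\tau .
\]
Since $\tau$ is an ideal of $\cO_\Gamma$ and $E_1\subset\m\cO_\Gamma$, we have
$E_1^2\subset\m E_1$. Choose $\widetilde P$ to restrict into $I$. Then
$\widetilde P^2$ maps into $B\cap\m(B+\tau)=\m B$, proving the claim.

The kernel of $\bM/P^2\to\bar B$ contains the image of $s\bN$, which has
dimension at least $r=h_S(1)$. Hence $b\ge2g-3+r$, while $a\ge3r-3$. Now
\eqref{E:lower} gives $t\ge3+(2g-6)/r\ge5-6/g$, a contradiction.
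\end{proof}

\begin{prop}\label{P:quadrics}
A general hyperplane section of $Z$ imposes independent conditions on quadrics.
\end{prop}
\begin{proof}
Let the hyperplane be $s=0$. At each point of the section, $Z$ is a multiple
smooth curve $y^n=0$ in a formal plane with coordinates $s,y$. So the section
has finitely many subschemes. Over an \'etale cover of an open set of
hyperplanes, they move in flat families on which the rank of the linear forms
is constant.

Suppose $\Gamma$ is a minimal subscheme that fails to impose independent
conditions. Let $m$ be its length, let $A\subset\cO_\Gamma$ be the image of $\bN$,
and put $r=\dim A$. By minimality, every nonzero functional on $\cO_\Gamma$
killing $A^2$ generates the dual of $\cO_\Gamma$. Hence such a functional
$\theta$ is unique up to scalar, and $h_\Gamma(2)=m-1$. The space $A$ is isotropic
for the nondegenerate form $\theta(ff')$, so $2r\le m$.

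Write $\Gamma=G\cap\{s=0\}$, where $G\subset Z$ is a union of germs $y^i=0$, and
put $\Gamma_j=G\cap\{s^j=0\}$. Using $s\bN$ we find $h_{\Gamma_2}(2)\ge m-1+r$.
Apply \eqref{E:lower} to the forms vanishing on $\Gamma$. We get $2m-2+r<5r$, so
$m=2r$. Clearly $r\ne1$. If $r=2$ or $3$, the span of $\Gamma$ carries at most
$r-2$ independent quadrics through $\Gamma$. Then $\Sigma\cap\{s=0\}$ contains a
line or conic through $\Gamma$. This is impossible, since $\Sigma$ is
one-dimensional there by Lemma~\ref{L:exc}. Thus $r\ge4$.

Let $z\in\bN$ vanish on $\Gamma$, and write $z|_G=sz'$. Move the hyperplane to
$s=\varepsilon f$, where $f\in\bN$ and $\varepsilon^2=0$. By constancy of rank,
$z$ deforms to a form vanishing on the moved subscheme. This says that
$fz'|_\Gamma\in A$. Hence $z'A\subset A$, so $z'\theta$ kills $A^2$, and
$z'|_\Gamma$ is a scalar. Therefore the space $P$ of forms vanishing on
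$\Gamma_2$ has codimension $r+1$. As $6r+1\ge5(r+1)$, it must satisfy
$a+b\le6r$.

Suppose some $z=s^2z''\in P$ does not vanish on $\Gamma_3$. The quadrics $s^2$
and $z\bN$ span at least two dimensions in $s^2\cO_\Gamma$, and $zs$ gives one in
$s^3\cO_\Gamma$. Then $a\ge3r-1$ and $b\ge h_{\Gamma_4}(2)\ge3r+2$, which is too
large.

So $P$ vanishes on $\Gamma_3$, and $b\ge a\ge h_{\Gamma_3}(2)\ge3r$. It follows
that $a=b=3r$, and $r=4$ by \eqref{E:lower}. The equality $a=b$ implies that $P$
generates an idempotent ideal of $\cO_\Sigma$. Its zero scheme is thus open and
closed in $\Sigma$, and is cut out in $\P^4$ by three quadrics. It is connected
and is not a surface, so it is a complete intersection. This contradicts
Lemma~\ref{L:exc}.
\end{proof}

In particular, every Cohen--Macaulay curve $Y\subset Z$ satisfies
\begin{equation}\label{E:hilb}
h_Y(2)\ge h_Y(1)+\deg Y .
\end{equation}

\subsection{The model and its cohomology}
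By Lemma~\ref{L:resolve}, $M$ generates $L^2$. A general pencil in $M$ gives a
morphism $\varphi:\tX\to\P^1_R$, which contracts only components in $|D|$. Its
restriction to $D$ factors through $\cZ$.

Let $\mathcal A\subset\varphi_*\cO_{\tX}$ be the preimage of $\varphi_*\cO_\cZ$. It
is locally free outside finitely many closed points. Its double dual is locally
free, because $R[x]$ is coherent of weak dimension two. Put
\[
X=\Spec_{\P^1_R}\mathcal A^{\vee\vee},\qquad \rho:\tX\to X,\qquad
\tau=\rho_*\cO(-D).
\]
Then $X_0$ is Cohen--Macaulay, $\rho$ is an isomorphism outside $|D|$, and $L$
descends to an ample line bundle on $X$. The inclusion
$\cO_\cZ\subset\cO_X/\tau$ is an equality outside a finite set.

\begin{prop}\label{P:model}
We have $H^0(X,L)=N$ and $H^0(X,L^n)=N^n+T_n$ for $n\ge1$. The trace embeds
$H^1(X,L)$ in $R$, and $H^1(X,L^n)=0$ for $n\ge2$.
\end{prop}
\begin{proof}
Let $s\in N$ be general, $n\ge2$, and $\sigma\in H^0(X,L^n)$. By
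Proposition~\ref{P:quadrics} and Nakayama's lemma, we can subtract an element of
$N^n$ so that $\sigma$ vanishes on $D\cap\{s=0\}$. Then $\sigma|_D$ is divisible by
$s$. The quotient lifts to some $\eta\in H^0(\tX,L^{n-1})$, because
$H^1(\o_{\tX}\otimes L^{n-2})$ is torsion-free. Thus $\sigma-s\eta\in T_n$. So
$\eta$ is regular at the generic points of $X_0$, and hence on $X$. We obtain
\[
H^0(X,L^n)=N^n+T_n+sH^0(X,L^{n-1}).
\]
For $N'=H^0(X,L)$ this gives $M(N')\subset M+sN'$, whence
$\Phi(N')\le\Phi(N)-t\len(N'/N)$. Since $c<t$, \eqref{E:ekeland} forces $N'=N$.
The formula for all $n$ follows by induction. In particular $\cO_X/\tau=\cO_\cZ$.

Proposition~\ref{P:quadrics} also shows that
$s:H^1(\cZ,L^{n-1})\to H^1(\cZ,L^n)$ is injective for $n\ge2$. So these groups
vanish. Hence for $n\ge1$, $H^1(X,L^n)$ is a quotient of
$H^1(X,\tau L^n)\subset H^1(\tX,\o\otimes L^{n-1})$. The last group is zero for
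$n\ge2$, and the trace identifies it with $R$ for $n=1$.
\end{proof}

Thus $\bN=H^0(X_0,L)$, $\bM=H^0(X_0,L^2)$ and $h^1(X_0,L)=1$. The scheme $Z$ is
the closed subscheme of $X_0$ defined by the image $\bar\tau$ of $\tau$, and $X_0$
is nodal outside $Z$. By duality, the identity of $\o_C$ extends to an inclusion
$L\subset\o_X$, which is injective on $H^1$.

\subsection{The Gorenstein property}
Let $Y$ be a reduced irreducible component of $X_0$ contained in $Z$. Let
$(\cO,\n)$ be the local ring of $X_0$ at its generic point. Elements of $\n$ lift
to $\m\cO_{\tX}$, so
\begin{equation}\label{E:socle}
\n\bar\tau=0 .
\end{equation}
If $P$ vanishes on $Y$, then \eqref{E:mobile} gives $T_2(N_\e)\subset\pi^\e L^2$
near a general point of $Y$. A functional on $\bM$ that factors through $\cO$
factors through a finite subscheme at such a point, and lifts through a finite
flat subscheme of $X$. So \emph{all functionals factoring through $\cO$ are
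mobile}.

\begin{lemma}\label{L:nonplanar}
Suppose $\dim\n/\n^2\ge2$. Then $t>2$. If $P$ is the space of forms vanishing on
$Y$, the image of $P^2$ in $\cO$ has dimension at most one, and it is zero unless
$t>3$.
\end{lemma}
\begin{proof}
Let $d=\deg Y$ and $r=h_Y(1)\le d+1$. Put $\iota=1$ if $X_0$ is irreducible, and
$\iota=0$ otherwise. Let $\Gamma\subset\tX_0$ be the part of a general hyperplane
section lying over $Y$. The restriction $T\to\o\otimes L|_\Gamma$ has corank
$h^0(L^{-1}(\Gamma))\le\iota$. So if $(\bar\tau+\n^2)/\n^2$ has dimension $e$ over
$k(Y)$, the image of $\bT$ in it has $k$-dimension at least $ed-\iota$.

If $Z$ is generically reduced along $Y$, then $\n=\bar\tau$ and $\n^2=0$. By
\eqref{E:hilb}, $a+b\ge2r+4d-1\ge6r-5$. As $r\ge2$, we get $t\ge5/2$.

Otherwise $Z$ contains a unique double structure $Y_2$ on $Y$. Put
$r_1=h_{Y_2}(1)-r$. Now $e\ge1$, and \eqref{E:hilb} gives
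\begin{equation}\label{E:count}
2r+r_1+(3+e)d-\iota\le(1+t)r<5r .
\end{equation}
Hence $d=r-1$ and $r+r_1\le3+\iota$. By Lemma~\ref{L:exc}, the quadrics defining
$\Sigma$ cut out a curve along $Y$. So a multiple structure on $Y$ in $\Sigma$ has
degree at most $2$ if it lies in a plane, and at most $4$ if it lies in a $\P^3$.
This leaves $(d,r_1)=(1,1)$, $(2,1)$ or $(1,2)$. Let $\cN^*$ be the ideal of $Y$
in $Y_2$.

In the first two cases, $Y_2$ is a complete intersection of quadrics in its
span, and $\cN^*=\cO_Y(-1)$. Suppose $Z$ contained a triple structure on $Y$.
Since $Z$ has embedding dimension at most two, the ideal of $Y_2$ in it would be
$\cO_Y(-2)$. The triple structure would then lie in the span of $Y_2$, violating
the degree bound. So $Z=Y_2$ generically, and $P$ has one-dimensional image in
$\cO/\bar\tau$. By \eqref{E:socle}, $P^2$ spans at most a line in $\cO$.

In these two cases \eqref{E:count} gives $t>3$, unless $d=e=\iota=1$ and $t=3$. In
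that event $2g-2$ is the length of $\cO$, which is at most $4$. So $g=3$, and
$t=3$ contradicts \eqref{E:t}.

In the third case $X_0$ is irreducible, $t\ge7/2$ and $\deg\cN^*\ge0$. Suppose
$\n^m\ne0=\n^{m+1}$ with $m\ge2$. By \eqref{E:socle}, multiplication gives a
nonzero map $(\cN^*)^m\to\cO_{X_0}$. A section of $(\cN^*)^m\otimes L$ then yields
a nonzero $z\in\bN$ with $z^2=0$ and $\dim z\bN\le2$. This contradicts
\eqref{E:raise}. So $\n^2=0$.
\end{proof}

\begin{prop}\label{P:gor}
We have $L=\o_X$.
\end{prop}
\begin{proof}
Dualizing $\tau\subset\cO_X$ at the generic points of $X_0$ gives
$L\subset\o_X\subset\rho_*\rho^*L$ there. At a generic point where $X_0$ is
Gorenstein we can write $L=f\o_X$, with $f^{-1}$ integral over $\cO_X$. Then $f$ is
a unit. So $\cG=\o_X/L$ is supported on components covered by
Lemma~\ref{L:nonplanar}.

Suppose $\cG\ne0$. A general $s\in N$ is a nonzerodivisor on $\cG$, and
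$\gamma=\len(\cG/s\cG)$ is positive. Measure Euler characteristics by length.
Serre duality exchanges the maps
\[
R\Gamma(L)\to R\Gamma(\o_X)\quad\text{and}\quad
R\Gamma(\cO_X)\to R\Gamma(\o_X\otimes L^{-1}).
\]
Hence $\chi(\cG)-\gamma=\chi(\cG\otimes L^{-1})=-\chi(\cG)$. Writing
$h=\len H^0(\cG)$, we find
\[
\gamma\le2h,\qquad \len H^0(\cG\otimes L)\le h+\gamma\le3h .
\]

For $u>0$ let $P_u\subset\bN$ be the image of $N\cap\pi^uH^0(\o_X)$. It vanishes
on $\tX_0$, and it vanishes on $X_0$ outside the support of $\cG$. Since
$H^0(\cG)=H^0(\o_X)/N$, the theory of elementary divisors gives
\[
\int_0^\infty\dim P_u\,du=h,\qquad
\int_0^\infty\dim P_u\bN\,du\le\len\big(H^0(\o_X\otimes L)/M\big)\le3h .
\]
If all the $P_u^2$ vanish, \eqref{E:raise} gives $t\le2$, contrary to
Lemma~\ref{L:nonplanar}. So $t>3$.

Let $\Gamma$ be the part of $\{s=0\}\subset X$ that meets $Z$. Let $\mathcal H_u$ be
the image of $L|_\Gamma\cap\pi^u\o_X|_\Gamma$ in $L|_{\Gamma_0}$, so that
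$\int\dim\mathcal H_u\,du=\gamma$. Consider a component of $X_0$ on which $P_u^2$ is
nonzero. It contributes at most one to $\dim P_u^2$. It contributes at least two
to $\dim\mathcal H_u$, since this module contains nilpotent elements with nonzero
product. Thus $\int\dim P_u^2\,du\le\gamma/2\le h$. Now \eqref{E:raise} gives
$t\le3$, a contradiction.
\end{proof}

\subsection{Planarity}
We now know that $X_0$ is Gorenstein, with $H^0(\cO_{X_0})=k$ and
$H^0(X_0,L^{-1})=0$.

\begin{lemma}\label{L:surj}
Let $u\in\bN$, and let $\Gamma'\subsetneq\{u=0\}$ be a finite subscheme of $X_0$
along which $u$ is a nonzerodivisor. Then $\bM\to L^2|_{\Gamma'}$ is surjective.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the part of $\{u=0\}$ supported on $\Gamma'$. The cokernel of
$\bM\to L^2|_\Gamma$ is dual to $H^0(L^{-1}(\Gamma))$. Multiplication by $u$ maps
this space to $H^0(\cO_{X_0})=k$, with kernel inside $H^0(L^{-1})=0$. So the
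space is zero unless $\Gamma=\{u=0\}$. In that case it is spanned by a generator
of the dual of $\cO_\Gamma$, which does not factor through a proper subscheme.
\end{proof}

\begin{prop}
The curve $X_0$ is locally planar.
\end{prop}
\begin{proof}
Suppose $x\in Z$ has embedding dimension at least three in $X_0$. For any
nonzerodivisor $u\in\m_x$, the ring $\cO_x/u$ is Gorenstein of embedding
dimension at least two. So $\m_x^2\not\subset(u)$.

Let $P$ consist of the forms vanishing at $x$. Apply Lemma~\ref{L:surj} to
$\cO_x/(u,\m_x^2)$ for a general $u\in P$. Together with the sections $u\bN$, this
shows that $\bM$ surjects onto $\cO_x/\m_x^2$. We show that the resulting
functionals are mobile. Then $a+b\ge1+4$, contrary to \eqref{E:lower}.

These functionals are spanned by those killing $(u,\m_x^2)$, for general
$u\in\m_x$. Such a functional is a Grothendieck residue
$\sigma\mapsto\Res_x(y\sigma/us)$, where $s\in N$ generates $L$ at $x$ and
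$y\in(u:\m_x^2)\subset\m_x$. Lift $u$ and $y$ to $X$. The functional lifts to the
sum of the residues at the zeros of $u$ specializing to $x$. By the residue
theorem \cite{FvdP}, this is the sum of the residues on the boundary annuli of
the formal fiber at $x$.

Since $u$ is general, $y/u$ is regular on each corresponding branch of $\tX_0$.
So on each annulus, a valuation $v$ close to the boundary has $v(y/u)\ge0$ and
$w_v(N)<0$. Now \eqref{E:mobile} applies.
\end{proof}

\subsection{Multiple components and deformations}
We may now identify Cohen--Macaulay subcurves of $X_0$ with effective cycles
$B\le X_0$. Let $r(B)$ and $q(B)$ be the ranks of $\bN$ and $\bM$ on $B$. By
\eqref{E:socle}, a component of multiplicity $n\ge2$ in $X_0$ has multiplicity at
least $n-1$ in $Z$. For nonzero $B$ supported on multiple components,
Lemma~\ref{L:surj} and \eqref{E:lower} give
\begin{align}
q(B)&\ge r(B)+\deg B&&\text{if }B\ne X_0,\label{E:q1}\\
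q(B)+q(2B)&<5r(B)&&\text{if }2B\le X_0.\label{E:q2}
\end{align}

Let $B$ be a connected reduced union of multiple components, of degree $d$. We
claim that $r(B)=d+1$. If $r(B)\le d$, then $q(2B)\ge r(B)+2d$. This holds even
when $2B=X_0$, since then $q(2B)=3d$. It contradicts \eqref{E:q2}. So $B$ has
minimal degree, and is a nodal tree of rational normal curves.

For a multiple component $Y$ of degree $d$, put $Y^2=-\deg I_Y/I_Y^2$. Define
intersection numbers with the other components by local lengths. If
$B+Y\le X_0$, then $I_B/I_{B+Y}$ is a line bundle on $Y$ of degree $-B\cdot Y$.
Adjunction reads $(X_0-Y)\cdot Y=d+2$.

\begin{lemma}\label{L:self}
Every multiple component satisfies $Y^2\ge0$.
\end{lemma}
\begin{proof}
First let $4Y\le X_0$. If equality holds, use adjunction. Otherwise
\eqref{E:q1} and \eqref{E:q2} give $2r(2Y)+6d<5r(2Y)$. So
$r_1:=r(2Y)-r(Y)\ge d$.

Let $U_i\subset H^0(I_Y/I_Y^2\otimes L^i)$, $i=1,2$, be the images of the sections
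of $\bN$ and $\bM$ vanishing on $Y$. Then $\dim U_1=r_1$, and $U_2$ contains
$U_1H^0(Y,L)$, which has dimension at least $r_1+d$. On the other hand
\eqref{E:q2} gives $\dim U_2\le d+2$.

Recall that $2Y\subset Z$ is embedded by $\bN$. If $r_1=1$, it is a plane double
line and $Y^2=1$. Otherwise $r_1=2$, and $U_2=U_1H^0(Y,L)$ has dimension $d+2$.
As $Y$ is cut out by quadrics, $U_2$ has no base points, so $U_1$ has none. The
basepoint-free pencil trick gives $h^0(\cO_{\P^1}(Y^2))=d$, so $Y^2=d-1$.

Now let $B$ be the union of the multiple components with $Y^2<0$, and suppose
it is nonempty. These components have multiplicity at most one in $X'=X_0-2B$.
Thus $\cO_{X'}$ is filtered by line bundles of nonpositive degree on integral
curves, and $H^0(X',L^{-1})=0$. Since $I_{2B}\otimes L=\o_{X'}$, it follows that
$\bM$ surjects onto $H^0(2B,L^2)$.

Let $B_1$ be a connected component of $B$, of degree $d$, with $m\le d$
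irreducible components. Then $B_1^2\le-m+2(m-1)\le d-2$. Hence
\[
q(B_1)+q(2B_1)\ge(2d+1)+(4d+2-B_1^2)\ge5(d+1),
\]
contrary to \eqref{E:q2}.
\end{proof}

The next statement completes the proof of Theorem~\ref{T:key}.

\begin{prop}
The curve $X_0$ belongs to $\cV$.
\end{prop}
\begin{proof}
Conditions (1) and (2) of the Introduction have been verified. The sheaf
$\mathcal T^1=\mathcal Ext^1(\Omega_{X_0},\cO_{X_0})$ is invertible on the singular
subscheme. On a multiple component $Y$ it restricts to
$L\otimes\det(\Omega_{X_0}|_Y)^{-1}$, which has degree
\[
e=X_0\cdot Y=d+2+Y^2\ge3 .
\]
Up to sheaves of finite length, $\mathcal T^1$ is therefore filtered by line
bundles on such curves $Y$ of degrees $(X_0-B)\cdot Y$, with $B\le X_0$. These
degrees are nonnegative by Lemma~\ref{L:self}. So $H^1(\mathcal T^1)=0$, and each
map $H^0(\mathcal T^1)\to H^0(\mathcal T^1|_Y)$ is onto. Thus the versal deformation
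space is smooth, and its tangent space surjects onto each $H^0(\mathcal T^1|_Y)$.

At a general point of $Y$, write $X_0=\{y^n=0\}$ in formal coordinates $x,y$. A
tangent vector gives a section $h(x)$ of $\mathcal T^1|_Y$. The ratio of two
sections with $dh/dx=0$ is a $p$th power. So such sections form a subspace of
codimension at least $e-\lfloor e/p\rfloor\ge2$.

Take an arc in the deformation space whose leading coefficient has $dh/dx\ne0$
for every $Y$. Its local equations have the form $f=y^n-\pi^ah(x,y,\pi)$. A
repeated factor of $f$ would divide $\partial h/\partial x$, whose reduction is
prime to $y$. So the geometric generic fiber of the arc is reduced.

Thus the tangent cone to the locus of nonreduced curves lies in finitely many
subspaces of codimension at least two. That locus therefore has codimension at
least two. For reduced locally planar curves, the deformation space maps
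smoothly to the product of the deformation spaces of the singularities, in
which the non-nodal locus has codimension at least two.
\end{proof}

\section{Lattices stable under the Cartier operator}\label{S:cartier}

A \emph{Cartier system} on $C$ is a collection of lattices $N_n\subset V_n$,
$0\le n\le10$, with $N_0=R$, such that
\[
N_iN_j\subset N_{i+j},\qquad
\cC(N_{i_1}\cdots N_{i_l})\subset N_{n+1}\quad\text{if }\textstyle\sum i_j=pn+1,
\]
whenever the target has degree at most $10$. Each $\cV$-model $X$ gives a
Cartier system $N_n=H^0(\o_X^n)$. The \emph{height} of a system, or of a
$\cV$-model, is $\deg N_2-(1+t)\deg N_1$.

\begin{prop}\label{P:cartier}
Let $N_\bullet$ be a Cartier system, $T_n=T_n(N_1)$, and $s\in N_1$ general.
Then $T_n\subset N_n+sT_{n-1}$ for $2\le n\le10$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{L:resolve} to $N_1$. We write $q=p^e$.

\emph{Step 1.} Choose general $f_0,f_1\in N_2$ with $f_1/f_0$ separating. Put
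\[
\mathcal M=\sum_{n\le10}R[f_0,f_1]N_n\subset\bigoplus_n V_n .
\]
Then $\mathcal M_n=N_n$ for $n\le10$. The module $\mathcal M$ is stable under $\cC$.
Indeed, it suffices to consider $f_0^if_1^jN_n$ with $i,j<p$, and its degree is at
most $4(p-1)+10\le9p+1$.

The canonical ring of $C$ is free over $K[f_0,f_1]$, with a basis in degrees at
most $5$. Scale this basis into $\mathcal M$. Consider the finitely many $v$ over
the Gauss valuation of $K(f_1/f_0)$. By separability, the maximum of their norms
is equivalent to the maximum of the Gauss norms of the coordinates in any fixed
basis. Applying this in even and in odd degrees, we find a constant $c_0$,
independent of $n$, such that
\[
\pi^{c_0}\sigma\in\mathcal M_n\quad\text{if }\sigma\in V_n\text{ and }
w_v(\sigma)\ge\tfrac n2w_v(N_2)\text{ for all }v .
\]

\emph{Step 2.} Let $w_v(L)$ be the weight of a local generator of $L$. Let
$\gamma\ge0$ be minimal with $\frac12w_v(N_2)\le w_v(L)+\gamma$ for all $v$. It is
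finite because $L^2$ is globally generated. Step 1 gives
$\pi^{c_0+n\gamma}T_n\subset\mathcal M_n$, so
\[
\pi^{(c_0+(q+1)\gamma)/q}\,\cC^e(T_{q+1})\subset N_2 .
\]
Let $e\to\infty$ and use Lemma~\ref{L:resolve}(4). We get
$w_v(N_2)\le2w_v(L)+\gamma$ when $v$ is centered outside $|D|$. When $v$ is centered
in $|D|$, we have $w_v(N_2)\le2w_v(N_1)=2w_v(L)$. Hence $\gamma\le\gamma/2$, so
$\gamma=0$. It follows that
\[
\pi^{c_0/q}\,\cC^e(T_{q(n-1)+1})\subset N_n\qquad(2\le n\le10).
\]

\emph{Step 3.} We claim that $T_n=\cC^e(T_{q(n-1)+1})+sT_{n-1}$. Granting this,
$\pi^{c_0/q}T_n\subset N_n+sT_{n-1}$ for every $q$, and the proposition follows.

By Nakayama's lemma and duality, we must show that multiplication by $s$ is
injective on the kernel of the $e$th Frobenius in $H^1(\tX_0,L^{1-n})$. Put
$\mathcal B=F^e_*\cO/\cO$. Since $\tX_0$ is nodal, $\mathcal B$ is the direct sum of
the corresponding vector bundles $\mathcal B_Y$ on the normalized components $Y$.
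For $j\ge0$, the kernel of Frobenius in $H^1(L^{-j})$ is
$\bigoplus_YH^0(\mathcal B_Y\otimes L^{-j})$.

If $Y\subset|D|$, then $s|_Y\ne0$, so $s$ is injective on that summand. Otherwise
$\deg_YL\ge\max(1,2g_Y-2)$. The bundle $\mathcal B_Y$ is filtered by subsheaves of
$F^i_*\o_Y$, $1\le i\le e$. So the summand is zero for $j\ge1$.
\end{proof}

\begin{coro}\label{C:min}
The height of any Cartier system is at least that of some $\cV$-model. If
$N_\bullet$ has minimal height, there is a $\cV$-model $X$ with
$H^0(\o_X^n)\subset N_n$ for all $n$, and with equality for $n=1,2$.
\end{coro}
\begin{proof}
Put $N_\circ=N_1+T_1\subset N_1^\sharp$. Since $N_\circ T_1\subset T_2$,
Proposition~\ref{P:cartier} gives $M(N_\circ)\subset N_2+sN_\circ$. Hence
\[
\Phi(N_\circ)+t\len(N_\circ/N_1)\le\deg N_2-(1+t)\deg N_1 .
\]
Theorem~\ref{T:key} now gives a $\cV$-model $X$, of height $\Phi(N)$, as in the
first assertion.

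If $N_\bullet$ is minimal, all these inequalities are equalities. So
$N_1=N_\circ=H^0(\o_X)$, and in particular $T_1\subset N_1$. By induction
$T_n\subset N_n$, and so $H^0(\o_X^n)=N_1^n+T_n\subset N_n$. For $n=2$ the degrees
agree.
\end{proof}

\section{$\Mg(\a)$ as a moduli space of curves}\label{S:git}

\subsection{The quotient problem}
Let $U\to\cV$ be the bundle of bases of the spaces $H^0(\o^n)$, $1\le n\le10$. Its
group $G$ is a product of general linear groups. In a family of Gorenstein
curves, the trace of the relative Frobenius is compatible with base change
\cite[\S3.6]{Con}. It gives linear maps from $H^0(\o^{pn+1})$ to the Frobenius
pullback of $H^0(\o^{n+1})$.

Record the structure constants of the finitely many operations in the
definition of a Cartier system. This gives an equivariant morphism from $U$ to a
representation of $G$. Let $A$ be the closure of its image. For a smooth curve
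over $K$, a choice of bases gives a point of $A(R)$ exactly when it spans a
Cartier system.

The morphism $U\to A$ is quasi-affine. Indeed, the canonical ring of a curve in
$\cV$ is free over the polynomial ring on a general bicanonical pencil, with
basis in degrees at most $5$. So it is determined, also in families, by its
multiplication in degrees at most $10$. This recovers the point of $U$ up to
rescaling the isomorphism $\cO(1)\simeq\o$. Thus the multiplication constants
define a monomorphism of finite type on $U/\mathbb G_m$, and such a morphism is
quasi-affine.

Let $\chi$ and $\psi$ be the rational characters of $G$ corresponding to
\[
\Lambda_t\quad\text{and}\quad
\sum_{n=3}^{10}\Big(\lambda_n-\lambda_1-\binom n2(\lambda_2-\lambda_1)\Big).
\]
The second class is trivial on $\FMg$ \cite[Theorem 5.10]{Mum}, hence on $\cV$.
Each character assigns a height to Cartier systems, by replacing $\lambda_n$ with
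$\deg N_n$. The $\chi$-height is the height of \S\ref{S:cartier}.

We use the following observation repeatedly. Let $\sigma$ be a semi-invariant
that does not vanish at $C$. Its valuation at a choice of bases equals the
height for its character, up to an additive constant. So a system on which
$\sigma$ is a unit has minimal height. The same holds for sections over $\cV$ and
heights of $\cV$-models. In particular, all $\cV$-models of $C$ have the same
$\psi$-height.

A point of $A$ is semistable for a character exactly when that character is
nonnegative on every one-parameter subgroup for which the point has a limit
\cite{King}. Up to conjugacy, these subgroups fill finitely many rational
polyhedral cones. So for small $\eta>0$, semistability for $\chi+\eta\psi$ means
that the pair $(\chi,\psi)$ is lexicographically nonnegative. Fix such an $\eta$.
Let $A^{ss}$ be the semistable locus, $U^{ss}$ its preimage, and
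$\cU=[U^{ss}/G]$.

\begin{prop}\label{P:finite}
The scheme $U^{ss}$ is nonempty and finite over $A^{ss}$.
\end{prop}
\begin{proof}
In characteristic zero there is an effective divisor of class
$a\lambda-\sum b_i\delta_i$ with $0<a/b_i\le\max(8,7+6/g)$ for all $i$. One takes the
Brill--Noether divisor for odd $g$ and the Petri divisor for even $g$
\cite{HM,EH}. By semicontinuity this class is effective in characteristic $p$.
Since $\Lambda_t=(12-t)\lambda-\delta$, some multiple of $\Lambda_t$ has a nonzero
section.

Let $C_0$ be a smooth curve over $k$ at which this section is nonzero. The
constant model of $C_0\otimes K$ has minimal height among $\cV$-models. By
Corollary~\ref{C:min}, it minimizes the $(\chi,\psi)$-height lexicographically
among all Cartier systems. One-parameter subgroups with a limit give such
systems, so $C_0$ is semistable.

For finiteness it suffices to prove properness. We check the valuative
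criterion on arcs whose generic point is a smooth curve, and we extend scalars
to $R$. A point of $A^{ss}(R)$ is then a Cartier system which is minimal for both
$\chi$ and $\chi+\eta\psi$. The first minimality gives a model $X$ as in
Corollary~\ref{C:min}. The second forces $N_n=H^0(\o_X^n)$ for all $n$. So the arc
lifts to $U^{ss}$.
\end{proof}

\subsection{Proofs of the theorems}
Invariant functions on $A$ give functions on $\FMg$, so they are constant. Hence
$A^{ss}$ has a projective quotient. By Proposition~\ref{P:finite}, so does
$U^{ss}$. This quotient is an adequate moduli space for $\cU$, and a multiple of
$\Lambda_t$ descends to an ample bundle on it. Therefore the ring
$\bigoplus_n\Gamma(\cU,n\Lambda_t)$ is finitely generated, and the quotient is its
$\Proj$.

Consider an arc $X$ in $\cV$ whose generic fiber is a smooth curve in $\cU$. By
semistable reduction \cite[Lemma 5.3]{Mum}, after a base change the generic
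fiber has a model $X'$ in $\cU$. This model has minimal height. We draw two
conclusions.

First, a section of $n\Lambda_t$ over $\cU$ has valuation on $X$ at least as large
as on $X'$, hence nonnegative. Since $\cV$ is normal, the section extends to
$\cV$. Thus
\[
\Gamma(\cU,n\Lambda_t)=\Gamma(\cV,n\Lambda_t)=\Gamma(\FMg,n\Lambda_t).
\]

Second, suppose that some section is nonzero at $X_0$. Then $X$ has the same
height as $X'$. A semi-invariant which is a unit on $X'$ is therefore a unit on
$X$, and $X_0\in\cU$. Hence $\cU=\FMg(\a)$. This proves Theorem~\ref{T:main1} in
characteristic $p$, subject to \eqref{E:t}.

The $\chi$-semistable points of $U$ include $U^{ss}$, and they lie over
$\FMg(\a)$. So they are exactly the points of $U^{ss}$. One-parameter subgroups
with a limit correspond to Cartier filtrations, and $\chi$ takes the value
$w_2-(1+t)w_1$ on them. As $1+t=13(1-\a)/(2-\a)$, we obtain
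Theorem~\ref{T:main2}(1). Part (2) holds because the finitely many cones above
do not depend on $t$.

\subsection{Genus five}\label{S:five}
It remains to treat $g=5$ and $19/5\le t<4$. Choose $t_0$ slightly less than
$19/5$, and let $\cU$ be the corresponding stack. We exhibit Cartier filtrations
with $w_2<\frac{24}5w_1$ at the generic points of three divisors.

At a general point of $\delta_1$ or $\delta_2$, the bundle $\o$ has a base point,
so $H^0(\o)^2\ne H^0(\o^2)$. Give weight $2n$ to $H^0(\o)^n$ and weight $2n-1$ to
the rest of $H^0(\o^n)$. This is a Cartier filtration, with $w_1=10$ and
$w_2\le47$.

The quadrics through a smooth trigonal curve cut out a cubic scroll. Give
weight $m$ to the linear forms vanishing on the directrix and weight $m-1$ to
the others. Take the induced filtration of the canonical ring. It is a Cartier
filtration for $m\gg0$, with $w_1=5m-2$ and $w_2=24m-10$.

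So $\cU$ misses these three divisors. Outside codimension two, it therefore
parametrizes complete intersections of three quadrics. For these, adjunction
gives $\lambda_2=5\lambda_1$. Thus $\Lambda_4$ is trivial on $\cU$.

A multiple of $\Lambda_4$ has a nonzero section on $\cV$, coming from the
Brill--Noether class. On $\cU$ this section is a nonzero constant. For $t_0<t<4$,
write $n\Lambda_t=n'\Lambda_{t_0}+n''\Lambda_4$ with $n,n',n''$ positive and
sufficiently divisible. Then
\[
\Gamma(\cV,n'\Lambda_{t_0})\subset\Gamma(\cV,n\Lambda_t)
\subset\Gamma(\cU,n\Lambda_t)=\Gamma(\cV,n'\Lambda_{t_0}).
\]
So the log canonical ring for $t$ is finitely generated, and the stack and the
model are the same as for $t_0$. This completes the proofs in characteristic
$p$.

\appendix
\section{Characteristic zero}

We deduce the remaining case of Theorem~\ref{T:main1}. It is enough to work over
$\mathbb Q$.

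The pair $(\FMg,\a\delta)$ corresponds to a Kawamata log terminal pair of log
general type on $\Mg$ \cite[Appendix A]{HH1}. By \cite{BCHM}, its ring is finitely
generated and it has a log canonical model $Y$. On a common resolution, the log
canonical divisor is the pullback of an ample divisor on $Y$ plus an effective
divisor exceptional over $Y$. These data, and the stack $\cV$, spread out over
some $\mathbb Z[1/m]$. After enlarging $m$ we obtain a morphism $\cU\to Y$ whose
fiber in each characteristic is $\FMg(\a)\to\Mg(\a)$.

We use the following criterion \cite[Theorem 5.4 and Remark 5.5]{AHH}. A stack
of finite type with affine diagonal in characteristic zero has a separated good
moduli space if maps to it extend over the closed points of
\[
[\Spec O[x]/\mathbb G_m]\quad\text{and}\quad
[\Spec \big(O[x,y]/(xy-\varpi)\big)/\mathbb G_m].
\]
Here $O$ runs over discrete valuation rings essentially of finite type, $\varpi$
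is a uniformizer, and $x,y$ have opposite weights.

The fibers $\cU_p$ have this extension property. Indeed, the induced map to
$Y_p$ factors through $\Spec O$, and over an affine open of $Y_p$ the stack is the
quotient of an affine scheme by $G$.

Now take a map to $\cU_{\mathbb Q}$ defined away from the closed point. The
bundles $H^0(\o^n)$, $n\le10$, and their multiplication maps extend over that
point, which is regular of codimension two. Spread everything out. For almost
all $p$, the multiplication constants at the closed point come from a curve in
$\cU_p$. By constructibility the same holds in characteristic zero. The graded
algebra presented by the extended constants thus has constant Hilbert function,
so it is flat. Its $\Proj$ is the required family.

Hence $\cU_{\mathbb Q}$ has a separated good moduli space $Y'$, which maps to
$Y_{\mathbb Q}$. Each map $\cU_p\to Y_p$ is surjective, and two points in the same
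fiber have intersecting closures. These properties are constructible, so they
hold in characteristic zero. Thus $Y'\to Y_{\mathbb Q}$ is bijective on geometric
points. Since $Y'$ is integral and $Y_{\mathbb Q}$ is normal, it is an isomorphism
by Zariski's main theorem. \qed

\end{document}
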